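\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\TT{\mathbb T}\def\VV{\mathbb V}
\def\eps{\varepsilon}\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}
\def\M{\mathcal M}\def\PP{\mathcal P}\def\Q{\mathcal Q}\def\T{\mathcal T}
\def\ac{\mathfrak a}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title{Arnold diffusion of the semimajor axes\\ along nearly circular planetary orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical arguments for the stability of semimajor axes concern light planets which revolve, well apart from each other, on nearly circular and nearly coplanar ellipses. We show that stability fails in this very regime. For any number $n\ge3$ of planets and for suitable, arbitrarily small masses, Newton's equations have solutions along which all eccentricities stay arbitrarily small forever and no two planets approach each other, while the semimajor axes of the $n-2$ outer planets follow a prescribed path. The size of the path does not depend on the masses. As in Arnold's example, the small parameters form a hierarchy. We prove that the relevant Melnikov coefficients do not vanish by continuing the motion to a complex collision. No numerical computation is used.
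\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Laplace--Lagrange regime}

Consider a Sun (body $0$) and $n$ planets, with masses $m_0,\dots,m_n$, which attract each other according to Newton's law. Let $a_j$ and $e_j$ be the osculating heliocentric semimajor axes and eccentricities. Laplace, Lagrange and Poisson found that, at the first orders in the masses, the $a_j$ have no secular variation. They had in mind systems like ours: the planets are light, the semimajor axes lie in a fixed compact set and away from each other, and the eccentricities and inclinations are small. We call this the \emph{Laplace--Lagrange regime}.

The modern stability theorems were proved in this regime. Many motions are quasiperiodic \cite{A63,F04,CP}, and the semimajor axes are stable for exponentially long times \cite{Ne,Ni}. Neither result prevents a semimajor axis from eventually moving by an amount independent of the masses. Arnold's example \cite{A64} suggests that this happens, and Herman \cite{He} asked whether a planet can even escape.

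Clarke, Fejoz and Guardia gave the first proofs of Arnold diffusion in the planetary problem. In \cite{CFG1} an eccentricity and an inclination drift while the axes stay almost constant. The authors observe there that a drift of the axes is a harder, a priori stable problem. In \cite{CFG2} they obtain a large drift of $a_3$ outside the Laplace--Lagrange regime. The mutual inclination of the inner planets exceeds $55^\circ$, and $a_3$ tends to infinity as the masses tend to zero, so that the outer mean motion is slower than the inner secular frequencies.

Other mechanisms in celestial mechanics keep the semimajor axis at a resonance \cite{FGKR,GKMR}, use nearly parabolic orbits \cite{DKRS}, or use the Lagrange points next to a primary \cite{Xu,CG}. Theorems on generic Hamiltonians, such as \cite{KZ} and the recent preprint \cite{Gu} in the analytic class, do not apply to a given system. To our knowledge, no solution was known which stays in the Laplace--Lagrange regime while a semimajor axis varies by an amount independent of the masses. We construct such solutions here.

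\subsection{Main results}

We normalize $m_0+m_1=1$. For an integer $N$, let
\[a_*=(1-1/N)^{-2/3}\]
be the radius of the exterior $N:(N-1)$ resonance with a planet of radius $1$.

\begin{theorem}[Main theorem]\label{main}
There is $N_0$ such that the following holds for all $N\ge N_0$ and $n\ge3$. Let $\delta>0$, and let $\A$ be a compact subset of
\[\{(\alpha_3,\dots,\alpha_n):\ 3^{2/3}<\alpha_3<\dots<\alpha_n\}.\]
For every sufficiently small $m_1>0$ outside a countable set, there is $\eps>0$ with the following property. If
\begin{equation}\label{masses}
0<m_2\le\eps,\qquad 0<m_j\le\eps m_2\quad(j\ge3),
\end{equation}
and if $\alpha:\RR\to\A$ is any path with Lipschitz constant at most $\eps m_2$, then the $(n+1)$-body problem has a planar solution, with all planets turning in the same direction, such that for all $t\in\RR$
\[
\max_{1\le j\le n} e_j(t)\le\delta,\qquad |a_1(t)-1|\le\delta,\qquad |a_2(t)-a_*|\le\delta,\qquad
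\max_{3\le j\le n}|a_j(t)-\alpha_j(t)|\le\delta .
\]
\end{theorem}

\begin{corollary}\label{cor}
Fix $N\ge N_0$, $\delta>0$ and a finite itinerary $\alpha^1,\dots,\alpha^k$ of points with $3^{2/3}<\alpha_3<\dots<\alpha_n$. In the spatial problem there is a nonempty open set of masses and initial conditions, with $m_1,\dots,m_n<\delta$, for which $(a_3,\dots,a_n)$ passes successively within $\delta$ of $\alpha^1,\dots,\alpha^k$. During this time all eccentricities and inclinations are at most $\delta$, and the mutual distances are bounded above and below by positive constants which do not depend on $\delta$, for $\delta$ small.
\end{corollary}

Some comments are in order.
\begin{itemize}
\item The set $\A$ is chosen before the masses. For instance, with three planets, $a_3$ can travel from $3$ to $1000$ and back infinitely many times, with $e_1,e_2,e_3\le10^{-6}$ throughout and with masses as small as we like.
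\item The $n-2$ outer axes move simultaneously and independently. They cross every resonance which lies on the path. The bound $3^{2/3}$ serves only to avoid the resonances of order one and two with planet $1$, and to fix the geometry.
\item Compared with \cite{CFG2}, the orbits are bounded uniformly in the masses, they are nearly circular and coplanar, and they are controlled for all time. On the other hand, \cite{CFG2} allows arbitrary fixed mass ratios and gives a time estimate which is polynomial in all the masses.
\end{itemize}

\subsection{Remark on Nekhoroshev theory}

Our solutions stay in the region of phase space studied in \cite{Ni}, and all their mean motions are of order one. The drift takes a time of order $1/(\eps m_2)$. We do not estimate $\eps$, and we expect it to be exponentially small in a power of $1/m_1$. Thus $m_1$ and $m_2$ play the roles of the two parameters in \cite{A64}: the first creates hyperbolicity and the second causes the drift.

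We do not treat fixed mass ratios or an arbitrary value of $a_2/a_1$. We do not construct escaping orbits either, so Herman's question is not answered here.

\subsection{Main ideas of the proof}

Planet $1$ is almost circular. Planet $2$ moves chaotically near the separatrix of the resonance $N:(N-1)$. Each outer planet stays close to a family of periodic orbits of the circular restricted problem, and is pushed along this family by planet $2$. Section~\ref{s:eq} writes the equations in this form. Three things then have to be proved.

\begin{itemize}
\item \emph{Planet $2$ has a horseshoe for arbitrarily small $m_1$} (Section~\ref{s:horse}). Homoclinic points near resonances were constructed in \cite{Vi}; the difficulty is that the splitting is extremely small. For large $N$ the return map is close to the standard map, as astronomers know \cite{Wi,DQT}. We check transversality when the parameter of the standard map equals $2$, and carry it to small masses by analyticity. This use of analyticity in a mass appears, for parabolic orbits, in \cite{Xi}.

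\item \emph{The Melnikov coefficients do not vanish at any radius} (Section~\ref{s:mel}). This is the main point, since a single degenerate radius would stop the drift. We fix the masses and let the order of the harmonic tend to infinity, following Darboux and Poincar\'e \cite[Ch.~VI]{Po}. The high harmonics are governed by the complex collisions of planets $1$ and $2$, and exactly one collision along the homoclinic orbit dominates the others.

\item \emph{The itinerary of planet $2$ can be used as a feedback control} (Section~\ref{s:shadow}). Producing a drift by choosing among hyperbolic orbits is the principle of the a priori chaotic theory \cite{BT,GT,GL}. Here the control must also keep all the other eccentricities of order $m_2$.
\end{itemize}

The constants are chosen in the following order: $N$; then $n$, $\A$, $\delta$; then the eccentricity $e$ of planet $2$; then $m_1$; then $\eps$. Each is large or small depending on the preceding ones.

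\section{The equations in a rotating frame}\label{s:eq}

\subsection{Coordinates}

Identify the plane with $\CC$, and write $x\wedge w=\Im(\bar xw)$, $\mu=m_1$ and $m=m_2$. The heliocentric positions $q_j$ satisfy
\[
\ddot q_j=-(m_0+m_j)\frac{q_j}{|q_j|^3}+\sum_{l\ne0,j}m_l\,\ac(q_j,q_l),\qquad
\ac(x,y)=-\frac{x-y}{|x-y|^3}-\frac y{|y|^3}.
\]
Write $q_1=re^{i\varphi}$, and set
\begin{gather*}
h=r^2\dot\varphi,\qquad \zeta=\frac{h^2}r-1-ih\dot r,\\
Y=(y,v)=e^{-i\varphi}(q_2,\dot q_2),\qquad X_j=(x_j,w_j)=e^{-i\varphi}(q_j,\dot q_j)\quad(j\ge3).
\end{gather*}
Thus $\zeta$ is the eccentricity vector of planet $1$ in the frame which turns with this planet. If $m_2=\dots=m_n=0$, $h=1$ and $\zeta=0$, then $Y$ and each $X_j$ obey the circular restricted problem, with Hamiltonian
\[
H(y,v)=\frac{|v|^2}2-\frac1{|y|}-y\wedge v+\mu U(y),\qquad U(y)=\frac1{|y|}-\frac1{|y-1|}+\Re y .
\]
Let $\mathcal X$ be its vector field and $\psi^t$ its flow.

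\subsection{The periodic orbits of the first kind}

Let $I$ vary in a compact interval of $(3^{2/3},\infty)$, and put $\nu(I)=I^{-3/2}-1\in(-1,-\frac23)$.

\begin{lemma}\label{l:first}
For small $\mu$, the circular orbits $x=Ie^{i\theta}$ continue analytically to periodic orbits of $H$ with frequency $\nu(I)$. Near them there are analytic coordinates $(\theta,I,z)\in\TT\times\RR\times\CC$ in which $I$ is a function of $H$, the periodic orbits are $\{z=0\}$, and
\[\dot\theta=\nu(I)+O(|z|),\qquad \dot z=i\kappa(I)z+O(|z|^2),\qquad 0<\kappa+1=O(\mu).\]
The orbits, and the differentials $dI$, $dz$, $d\bar z$ along them, extend holomorphically to a neighbourhood of the strip $|\Im\theta|\le\log(I/\sqrt{a_*})$. They depend analytically on $\mu$, and at $\mu=0$ the coordinate $z$ is the eccentricity vector.
\end{lemma}

\begin{proof}
For $\mu=0$, the vector $z=-i(x\wedge w)w-x/|x|$ satisfies $\dot z=-iz$. The nontrivial multipliers of a circular orbit are therefore $e^{\pm2\pi i/\nu}$, which are not real. The period and the energy are strictly monotone in $I$. So the implicit function theorem continues the orbits, the Floquet exponent $\kappa$ and the Floquet covector $dz$. These objects solve differential equations in $\theta$, and for $\mu=0$ there is no collision $x=1$ or $\bar x=1$ in the strip $|\Im\theta|<\log I$. This gives the extension.

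The derivative of $\kappa$ at $\mu=0$ is a linear functional of $U$ which is invariant under rotations. We may thus replace $U$ by its circular mean $\bar U(\rho)=-\sum_{l\ge1}c_l\rho^{-2l-1}$, where $c_l>0$. In a central potential, $\kappa+1$ is the angular frequency minus the radial frequency. The difference of their squares is $-\mu(\bar U''+2\bar U'/\rho)$, which is positive.
\end{proof}

In particular, for small $\mu>0$,
\begin{equation}\label{nonres}
1,\ \kappa,\ 2\kappa,\ \kappa+1,\ \kappa-1\ \notin\ \nu\ZZ .
\end{equation}
We write $z^0=I$, $z^1=z$ and $z^{-1}=\bar z$. A direct computation shows that on the circular orbits, at $\mu=0$,
\begin{equation}\label{dw}
\partial_wH=-\tfrac i2\nu\bar x,\qquad \partial_wz=-\tfrac{3i}2\sqrt I,\qquad \partial_w\bar z=-\tfrac i2I^{-3/2}\bar x^2 .
\end{equation}
Hence, for small $\mu$, none of the functions $\partial_wz^\iota$ vanishes in the strip.

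\subsection{The reduced equations}

Let $M$ be a part of a level $\{H=E\}$ close to the circular orbit of radius $a_*$. It will be chosen in Section~\ref{s:horse}. Use the coordinates $(\theta_j,I_j,z_j)$ for $X_j$. For $\alpha\in\A$, put
\[
u=\frac1m\big((I_j-\alpha_j)_{j\ge3},\,(z_j)_{j\ge3},\,\zeta\big)\in\VV=\RR^{n-2}\times\CC^{n-2}\times\CC .
\]
Let $\Omega$ be the skew-symmetric operator which multiplies these components by $0$, $i\kappa(\alpha_j)$ and $-i$ respectively. We also write $\nu=(\nu(\alpha_j))_{j\ge3}$.

\begin{proposition}\label{p:red}
Assume \eqref{masses}. Fix suitable values of the energy and the angular momentum, and correct $(I_j,z_j)$ by suitable terms linear in $\zeta,\bar\zeta$. For every $R$, the equations of motion on $|u|\le R$ then become a system on $M\times\TT^{n-2}\times\VV$ of the form
\begin{equation}\label{red}
\dot Y=\mathcal X(Y)+O(\eps),\qquad \dot\theta=\nu+O(\eps),\qquad \dot u=\Omega u+f(\theta,Y)+O(\eps).
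\end{equation}
The errors are in the $C^1$ norm, uniformly in $\alpha$, with constants depending on $R$ and $\mu$. The $\zeta$-component of $f$ is
\[g(Y)=2\Im\ac(1,y)-i\Re\ac(1,y).\]
The $z_j^\iota$-component is $f^\iota(\theta_j,Y;\alpha_j)$, where
\begin{equation}\label{fiota}
f^\iota(\theta,Y;I)=-\frac{(x-y)\,\partial_wz^\iota+(\bar x-\bar y)\,\partial_{\bar w}z^\iota}{|x-y|^3}+\sum_lb_l(\theta)g_l(Y)
\end{equation}
is evaluated on the periodic orbit $I$. The sum is finite, the $b_l$ are holomorphic in the strip of Lemma~\ref{l:first}, and the $g_l$ are polynomials in $y,\bar y,v,\bar v,|y|^{-1},|y-1|^{-1}$. Finally, $f^0$ has zero mean in $\theta$.
\end{proposition}

\begin{proof}
Passing to Jacobi coordinates, we find for the angular momentum $\mathcal C$ and the energy $\mathcal E$
\begin{align*}
\mathcal C&=\mu(1-\mu)h+m\big((y-\mu)\wedge(v-i\mu)+o\big),\\
\mathcal E-\mathcal C&=-\mu(1-\mu)\Big(h+\frac{1-|\zeta|^2}{2h^2}\Big)+m\big(H(Y)-\tfrac12\mu^2+o\big),
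\end{align*}
where $o=O(|h-1|+|\zeta|+\eps)$. Fix $\mathcal C=\mu(1-\mu)$ and $\mathcal E-\mathcal C=-\frac32\mu(1-\mu)+m(E-\frac12\mu^2)$. The first equation gives $h=1+m(h_1(Y)+O(\eps))$, with $h_1$ a polynomial. The function $h+1/(2h^2)$ is critical at $h=1$, so the second equation gives $H(Y)=E+O(\eps)$. The common level is thus a graph over $M\times\TT^{n-2}\times\{|u|\le R\}$, and we project along a fixed direction transverse to $M$.

This yields the first two equations. Differentiating $\zeta$ gives $\dot\zeta=-i\zeta+m(g+O(\eps))$. Up to $O(\eps m)$, planet $j\ge3$ is governed by the Hamiltonian
\[
H(X)+m\Big(-\frac1{|x-y|}+\frac{\Re(\bar xy)}{|y|^3}+h_1(Y)H_1(X)\Big)+\Re\zeta\;H_2(X).
\]
Here $H_1$ and $H_2$ are the derivatives, with respect to $h$ and $\Re\zeta$, of
\[
\frac{|w|^2}2-\frac{1-\mu}{|x|}-\frac h{r^2}\,x\wedge w-\frac\mu{|x-r|}+\frac{\mu\Re x}{r^2},\qquad r=\frac{h^2}{1+\Re\zeta}.
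\]
To remove the contribution of $H_2$, replace $I$ by $I+\Re(\phi_0\zeta)$ and $z$ by $z+\phi_+\zeta+\phi_-\bar\zeta$, where the functions $\phi_0,\phi_\pm$ of $(\theta,I)$ solve, on the periodic orbits,
\[
(\nu\partial_\theta-i)\phi_0=-\{I,H_2\},\qquad (\nu\partial_\theta\mp i-i\kappa)\phi_\pm=-\tfrac12\{z,H_2\}.
\]
By \eqref{nonres} these equations have periodic solutions, holomorphic in the strip. The change adds $\Re(\phi_0g)$ and $\phi_+g+\phi_-\bar g$ to the forcing, which gives \eqref{fiota}.

Since $I$ is a function of $H$, its bracket with any function is a multiple of a $\theta$-derivative along the periodic orbit. Such a bracket has zero mean. Hence so do $\phi_0$ and $f^0$.
\end{proof}

\section{A horseshoe at the resonance}\label{s:horse}

\subsection{Reduction to the standard map}

For planet $2$ we use the canonical variables $(L,\vartheta,\Gamma,\sigma)$. Here $L^2$ is the semimajor axis, $L-\Gamma$ is the angular momentum, $\vartheta$ is the mean longitude and $-\sigma$ is the longitude of the perihelion, both in the rotating frame. Then
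\[H=-\frac1{2L^2}-L+\Gamma+\mu U .\]
Given $e>0$, let $L_*=\sqrt{a_*}$ and $\Gamma_*=L_*(1-\sqrt{1-e^2})$, and take $E=-1/(2L_*^2)-L_*+\Gamma_*$. Let
\[
c_H=\int_\RR\frac{\frac23\cos t+2t\sin t}{(\frac49+t^2)^{3/2}}\,dt,\qquad K=6\pi c_HN^5e\mu,\qquad p=-6\pi N^3(\Gamma-\Gamma_*),\qquad P=\frac p{\sqrt K}.
\]
After an integration by parts, $c_H$ is a positive combination of Fourier transforms of $(\frac49+t^2)^{-1/2}$ and $(\frac49+t^2)^{-3/2}$. These functions are mixtures of Gaussians, so $c_H>0$.

Let $\Sigma$ be the section $\{\vartheta=\pi,\ |P|\le10\}$ of the level $H=E$. On $\Sigma$ we use the coordinates $(\sigma,P)$, with $\sigma$ shifted by $\pi N$. Let $\PP:(\sigma,P)\mapsto(\sigma',P')$ be the return map and $\T$ the return time. Let $\sigma_c$ be the value of $\sigma$ at the intermediate conjunction $\vartheta=0$. We let the parameters vary in the connected set
\[\Q=\{(e,K):\ 0<Ne\le e_0,\ \ 0<K\le2(Ne/e_0)^4\}.\]

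\begin{lemma}\label{l:hill}
For every $\eta>0$ there are $e_0>0$ and $N_0$ such that, for $N\ge N_0$ and $(e,K)\in\Q$,
\[
\sigma_c=\sigma+\sqrt K\big(\tfrac12P+r_1\big),\qquad P'=P+\sqrt K(\sin\sigma_c+r_2),\qquad \sigma'=\sigma_c+\sqrt K\big(\tfrac12P'+r_3\big),
\]
with $\|r_i\|_{C^2}\le\eta$.
\end{lemma}

\begin{proof}
We let the initial point vary in a thin complex neighbourhood of $\Sigma$, so that uniform bounds imply $C^2$ bounds. Take $\vartheta$, decreasing from $\pi$ to $-\pi$, as the independent variable, and put $d=|\vartheta|+1/N$. We assume that $|\Im\sigma|\le1$ and $p=O(\sqrt K)$ along the orbit; the estimates below show that these bounds persist. Constants may depend on $e_0$, but not on $N$, $e$ or $K$.

On $\Q$ we have $\sqrt K=O(N^2e^2)$. Hence $\Gamma=\Gamma_*(1+O(1/N))$ and $L=L_*+O(N^{-2})$. If $e_0$ is small, both $y-1$ and $\bar y-1$ have modulus at least a constant times $d$. So
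\[U=O(d^{-1}),\qquad \partial_LU=O(d^{-2}),\qquad \partial_\sigma U=O(ed^{-2}),\qquad \partial_\Gamma U=O(e^{-1}d^{-2}).\]
Solving $H=E$ for $L$ gives $-1/\dot\vartheta=N+p/2\pi+O(\sqrt K/N+\mu N^3/d)$. Therefore
\begin{align*}
\frac{d\sigma}{d\vartheta}&=-N-\frac p{2\pi}+O\Big(\frac{\sqrt K}N+\frac{\mu N^3}d+\frac{\mu N}{ed^2}\Big),\\
\frac{dp}{d\vartheta}&=-6\pi N^4\mu\,\partial_\sigma U\,\big(1+O(1/N)\big)=O\Big(\frac K{Nd^2}\Big).
\end{align*}
The error in the first equation has integral $O(\sqrt K\log N/N)$. By the second equation, $p$ is within $O(K/(Nd))$ of its initial value for $\vartheta>0$, and of its final value for $\vartheta<0$. Thus $r_1,r_3=O(\log N/N)$.

Now put $t=-N\vartheta$. As $N\to\infty$, on bounded intervals of $t$, the quantity $N(y-1)$ is approximated by
\[\mathsf y(t,\sigma_c)=\tfrac23-it+Ne\big(-\cos(\sigma_c+t)+2i\sin(\sigma_c+t)\big),\]
and $\partial_\sigma U/(N^2e)$ is approximated by $-(Ne)^{-1}\partial_{\sigma_c}|\mathsf y|^{-1}$, uniformly on $\Q$. Since $dp/dt=O(K(1+|t|)^{-2})$, dominated convergence gives
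\[
p'-p=\frac K{c_H}\Big(-\frac1{Ne}\int_\RR\partial_{\sigma_c}|\mathsf y|^{-1}dt+o(1)\Big).
\]
The term of $|\mathsf y|^{-1}$ which is linear in $Ne$ has integral $Ne\,c_H\cos\sigma_c$. Hence $r_2=O(e_0)+o(1)$, with an absolute constant in the first term.
\end{proof}

\subsection{The homoclinic orbit}

For $r_i=0$, the map is the standard map in the variables $(\sigma_c,p)$. By Appendix~\ref{a:std}, for every $K>0$ the unstable branch of its fixed point $0$ meets the line $\sigma_c=\pi$ transversally at their first intersection. For $K=2$ the resulting homoclinic orbit is transverse.

For small $K$, the map $\PP$ is $\mathrm{id}+\sqrt K\big((P,\sin\sigma)+O(\eta+\sqrt K)\big)$ in $C^2$. The graph transform for such maps converges uniformly in $K$, and shows that the unstable branch is $C^1$-close to the separatrix of the pendulum (compare \cite{FS}). For the remaining compact range of $K$, invariant manifolds depend continuously on the map.

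We fix $\eta$ small enough for these perturbation arguments. Then, for all parameters in $\Q$, the map $\PP$ has a unique fixed point $Z_*$ near the origin, and it is hyperbolic. Its unstable branch first meets $\{\sigma_c=\pi\}$, transversally, at a point $Z_0$.

The flow is reversed by $(\vartheta,\sigma)\mapsto(-\vartheta,-\sigma)$. This symmetry preserves the periodic orbit $\gamma$ through $Z_*$ and fixes the points with $\vartheta=0$, $\sigma=\pi$. So the orbit $Z_k=\PP^kZ_0$ is homoclinic to $Z_*$. Put
\[T=\T(Z_*),\qquad \tau=\sum_{k\in\ZZ}\big(\T(Z_k)-T\big),\]
and let $t_k$ be the time of passage at $Z_k$, with $t_0=0$.

The points $Z_*$, $Z_0$, the numbers $T$, $\tau$, and the splitting angle at $Z_0$ are real-analytic on $\Q$. The angle is nonzero at $(e_0/N,2)$. Consequently:
\begin{equation}\label{transv}
\text{for $e$ outside a countable set, the splitting angle vanishes for countably many $\mu$ at most.}
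\end{equation}

\subsection{The limit of small mass}

Now fix $N$ and $e$, and let $\mu\to0$. Consider two Kepler motions with semimajor axes $1,a_*$ and eccentricities $e_1,e$. Let $\sigma_1,\sigma$ be their mean anomalies when their mean longitudes coincide. The time average of $1/|q_1-q_2|$ has the classical expansion \cite[App.~B]{MD}
\begin{multline}\label{W}
W=W_0+Ae\cos\sigma+A_1e_1\cos\sigma_1+e^2(S+B\cos2\sigma)\\
+ee_1\big(S_1\cos(\sigma-\sigma_1)+B_1\cos(\sigma+\sigma_1)\big)+O(e^3+e^2e_1+e_1^2).
\end{multline}
Put $\tilde S=S_1-2SA_1/A$ and $\tilde B=B_1-2BA_1/A$. We show in Appendix~\ref{a:lap} that, for large $N$,
\begin{equation}\label{lap}
A>0,\qquad 3\tilde S\ne\tilde B .
\end{equation}
For $e_1=0$, we write $W(\sigma)$ and $W_e(\sigma)=\partial_eW$. Both functions are even.

Along a resonant Kepler orbit, the mean of $U$ is $1/a_*-W$. Hence
\[\PP=\mathrm{id}+\sqrt K\big(c_1P,-c_2W'(\sigma)\big)+O(\mu)\]
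with constants $c_1,c_2>0$. Let $\sigma(s)$ be the separatrix of this limit pendulum, with $\sigma(0)=\pi$. The points $Z_k$ are asymptotic to its points of parameter $s=k\sqrt K$, and $|Z_k-Z_*|\le Ce^{-c\sqrt K|k|}$ uniformly in $\mu$.

The longitude of the perihelion in a fixed frame is $t-\sigma$, and its derivative is $-\mu\partial_\Gamma U$. So, with a constant $c_3>0$ and with the lifted angle $\sigma$,
\begin{equation}\label{ret}
\T(Z)=2\pi N+\sigma'-\sigma+c_3\mu D(Z),\qquad D=W_e(\sigma)+O(\sqrt\mu)\ \text{ in }C^1 .
\end{equation}
For small $e$ we have $W_e(0)>0$, and $W_e(\sigma)<W_e(0)$ for $\sigma\notin2\pi\ZZ$. It follows that $T=2\pi N+O(\mu)$, that $e^{iT}\ne1$, and that
\[
\tau=2\pi+\frac{c_3\mu}{\sqrt K}\Big(\int_\RR\big(W_e(\sigma(s))-W_e(0)\big)\,ds+o(1)\Big).
\]
The integral is negative and $\mu/\sqrt K$ is of order $\sqrt\mu$. So the analytic function $\tau/T$ of $\mu$ is not constant.

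\begin{proposition}\label{p:horse}
For small $e$ outside a countable set, and small $\mu$ outside a countable set, the homoclinic orbit is transverse and $\tau/T$ is irrational. The flow $\psi^t$ then has a topologically mixing hyperbolic basic set $\Lambda$, which contains $\gamma$ and the homoclinic orbit and lies in a small neighbourhood of them. Every sequence of large integers occurs in $\Lambda$ as the numbers of returns to $\Sigma$ between successive passages near $Z_0$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{transv} and the preceding paragraph. The Smale--Birkhoff theorem gives $\Lambda$. A basic set of a flow is either mixing or a suspension with constant time \cite{Bo,FH}. In the second case all periods would lie in a discrete subgroup of $\RR$. But $\Lambda$ has periods $T$ and $kT+\tau+o(1)$ for $k\to\infty$, and $\tau/T$ is irrational.
\end{proof}

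We take for $M$ a neighbourhood of $\Lambda$ in its energy level. On $M$, the elements of planet $2$ are $a_2=a_*+O(\sqrt\mu)$ and $e_2=e+O(\sqrt\mu)$.

\section{Computation of the Melnikov coefficients}\label{s:mel}

Let $F:M\to\CC$ be of class $C^1$ and let $\omega\ne0$. Put
\[J(Z)=\int_0^{\T(Z)}F(\psi^tZ)\,e^{i\omega t}\,dt .\]
If $e^{i\omega T}=1$, define $\M(F,\omega)=J(Z_*)$. Otherwise, choose a $C^1$ function $\B$ on $\Sigma$ such that
\[J^\B(Z)=J(Z)-\B(Z)+e^{i\omega\T(Z)}\B(\PP Z)\]
vanishes at $Z_*$, and define
\[\M(F,\omega)=\sum_{k\in\ZZ}e^{i\omega t_k}J^\B(Z_k).\]
Two choices of $\B$ agree at $Z_*$, so their contributions differ by a telescoping sum equal to zero. Thus $\M$ does not depend on $\B$, and it is linear in $F$.

For $\alpha\in\A$, $\theta\in\TT^{n-2}$ and $\xi\in\VV$, consider the quasiperiodic function of time
\begin{equation}\label{calF}
\F(t,Y)=\big\langle e^{t\Omega}\xi,\,f(\theta+\nu t,Y)\big\rangle=\sum_\omega\F_\omega(Y)e^{i\omega t}.
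\end{equation}
By \eqref{nonres}, and because $f^0$ has zero mean, $\F_0=0$. The goal of this section is the following result.

\begin{theorem}\label{t:mel}
If $e$ and then $\mu$ are small enough, then for all $\alpha\in\A$, all $\theta$ and all $\xi\ne0$, there is $\omega\ne0$ such that $\M(\F_\omega,\omega)\ne0$.
\end{theorem}

\subsection{The eccentricity of planet $1$}

\begin{lemma}\label{l:zeta}
If $e$ and then $\mu$ are small enough, then $\M(g,1)\ne0$.
\end{lemma}

\begin{proof}
Give planet $1$ a small eccentricity vector $\mathbf e$ in the fixed frame. In the uniformly rotating frame, it is displaced by $-\Re\zeta-2i\Im\zeta$, where $\zeta=\mathbf ee^{-it}$. The work of $\ac(1,y)$ along this displacement is $\Re(-ige^{it}\bar{\mathbf e})$. So $-iJ$ is the gradient in $\mathbf e$ of the time integral of the disturbing function of planet $1$. Along a resonant Kepler orbit the indirect part contributes nothing, since it has no resonant harmonic for $N\ge4$. From \eqref{W} we get $J(Z)=c\,e^{-i\sigma}Q(Z)$, where $c\ne0$ is constant, $Q=Q_0(\sigma)+O(\sqrt\mu)$ in $C^1$, and
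\[Q_0(\sigma)=A_1e^{i\sigma}+e(S_1+B_1e^{2i\sigma})+O(e^2),\qquad Q_0(-\sigma)=\overline{Q_0(\sigma)} .\]
Take for $\B$ the appropriate multiple of $e^{-i\sigma}$. By \eqref{ret},
\[
J^\B(Z)=c\,e^{-i\sigma}\Big(Q(Z)-Q(Z_*)\frac{1-e^{ic_3\mu D(Z)}}{1-e^{ic_3\mu D(Z_*)}}\Big).
\]
Also by \eqref{ret}, the phase $t_k-\sigma(Z_k)$ is constant modulo $2\pi$ up to $O(\mu|k|)$. The terms of the series are $O(e^{-c\sqrt K|k|})$. So, as $\mu\to0$, the quantity $\sqrt K\,\M(g,1)$ converges to a nonzero multiple of
\[\int_\RR\Big(Q_0(\sigma(s))-Q_0(0)\frac{W_e(\sigma(s))}{W_e(0)}\Big)\,ds .\]
The imaginary part vanishes by symmetry. The integrand does not change if we subtract $(A_1/A)W_e$ from $Q_0$. Hence its real part is
\[e\big(\tilde S(1-\cos\sigma)+\tilde B(\cos2\sigma-\cos\sigma)\big)+O(e^2)(1-\cos\sigma).\]
As $e\to0$, the ratio of $ds$ to $d\sigma/\sin(\sigma/2)$ tends uniformly to a positive constant. Moreover,
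\[
\int_0^{2\pi}\frac{1-\cos\sigma}{\sin(\sigma/2)}\,d\sigma=8,\qquad \int_0^{2\pi}\frac{\cos2\sigma-\cos\sigma}{\sin(\sigma/2)}\,d\sigma=-\frac83 .
\]
The integral is therefore a nonzero multiple of $e(3\tilde S-\tilde B+o(1))$, and \eqref{lap} concludes the proof.
\end{proof}

The term of order zero in $e$ cancels in this computation. This reflects the additional integral of the first order resonant model \cite{SF}.

\subsection{The outer planets}

Fix a radius $I$ and $\iota\in\{0,1,-1\}$. In this subsection $\nu=\nu(I)$. Let $F_j(Y)$ be the $j$-th Fourier coefficient of $f^\iota(\cdot,Y;I)$, and let $\omega_j=j\nu-\iota\kappa$.

\begin{proposition}\label{p:high}
If $e$ and then $\mu$ are small enough, uniformly for $I$ in a compact interval, there are real numbers $G_*(I)$ and $G_0(I)$ such that, as $j\to+\infty$:
\begin{itemize}
\item $|\M(F_j,\omega_j)|\asymp e^{jG_*}$ along the $j$ for which $e^{i\omega_jT}=1$;
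\item $|\M(F_j,\omega_j)|\asymp e^{jG_0}$ along any sequence on which $|e^{i\omega_jT}-1|$ is bounded away from $0$.
\end{itemize}
As $e,\mu\to0$, both $G_*/|\nu|$ and $G_0/|\nu|$ converge uniformly to
\begin{equation}\label{rate}
-N\log a_*-\frac{\log(I/a_*^2)}{1-I^{-3/2}},
\end{equation}
which is a strictly decreasing function of $I$.
\end{proposition}

We stress that $\mu>0$ is fixed when $j\to\infty$. The implied constants depend on $\mu$.

\begin{proof}
\emph{Step 1: the complex collision.} For complex time, let $y^*$ denote the continuation of $\bar y$, and similarly for $x^*$. The equation of motion and the energy relation read
\begin{align*}
\ddot y+2i\dot y-y&=-(1-\mu)y(yy^*)^{-3/2}-\mu-\mu(y-1)^{-1/2}(y^*-1)^{-3/2},\\
\dot y\dot y^*&=\Psi(y,y^*)+2\mu(y-1)^{-1/2}(y^*-1)^{-1/2},
\end{align*}
where $\Psi$ is holomorphic away from $yy^*=0$.

For $e=\mu=0$, the orbit which starts on $\vartheta=\pi$ is $y=-a_*e^{-it/N}$, $y^*=a_*^2/y$. In the half-strip $0\le\Re t\le2\pi N$, $\Im t\le0$, it has exactly one collision. This is $y=1$, at $t_c=\pi N-iN\log a_*$. There $y^*=a_*^2\ne1$ and $\dot y\ne0$.

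Near $t_c$, set $y=1+s^2$ and take $s$ as the independent variable. Then
\begin{equation}\label{reg}
\frac{dt}{ds}=\frac{2s}{\dot y},\qquad \frac{dy^*}{ds}=\frac{2s\Psi+4\mu(y^*-1)^{-1/2}}{\dot y^2},\qquad \frac{d\dot y}{ds}=\frac{2s\,\ddot y}{\dot y}.
\end{equation}
The right-hand sides are holomorphic in $(s,y^*,\dot y,\mu)$, including at $s=0$.

Fix a small $s_0>0$, and define $\beta$ by $a_*e^{-\beta/N}=1-s_0^2$. We deform the interval $[0,\T(Z)]$ into three parts:
\begin{itemize}
\item the vertical segment from $0$ to $-i\beta$;
\item a contour $\mathcal C$ from $-i\beta$ to $\T(Z)-i\beta$;
\item the vertical segment from $\T(Z)-i\beta$ to $\T(Z)$.
\end{itemize}
For $e=\mu=0$, the contour $\mathcal C$ runs horizontally to the point below $t_c$, follows the segment from $s=is_0$ to $s=-is_0$, and then continues horizontally. The swept region is compact, and on it the equations are regular in $t$ or in $s$. So the solution and the contour persist for small $e$ and $\mu$, analytically in $\mu$ and in the initial point.

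\emph{Step 2: the Fourier coefficients.} Put $\chi=e^{i\theta}$. On the annulus $1\le|\chi|\le I/\sqrt{a_*}$ we have $x=I\chi+O(\mu)$ and $x^*=I/\chi+O(\mu)$. On the swept region, up to small errors, $|y|\le a_*$ and $a_*\le|y^*|\le a_*^2<2<I$. So $x\ne y$ on the annulus, and the equation $x^*=y^*$ has exactly one root $\chi_0(y^*)$ there. This root is simple and interior.

In particular $F_j(\psi^tZ)$ extends to the swept region, with at most a pole at $s=0$. The first term of \eqref{fiota} is
\[
-\partial_wz^\iota\,(x-y)^{-1/2}(x^*-y^*)^{-3/2}-\partial_{\bar w}z^\iota\,(x-y)^{-3/2}(x^*-y^*)^{-1/2}.
\]
It has the form $\Xi(\chi)(1-\chi/\chi_0)^{-3/2}$, with $\Xi$ holomorphic on the annulus, and $\Xi(\chi_0)\ne0$ by \eqref{dw}. By Darboux's method, its $j$-th coefficient is
\begin{equation}\label{darboux}
j^{1/2}\chi_0^{-j}\big(\Xi_0(y,y^*)+O(1/j)\big),
\end{equation}
uniformly, where $\Xi_0$ is holomorphic and nonzero. This coefficient is regular at $s=0$. The coefficient of $\sum b_lg_l$ is $O((I/\sqrt{a_*})^{-j})$ on compact sets which avoid $s=0$.

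\emph{Step 3: the saddle point.} Let $\B_j(Z)$ and $\tilde J_j(Z)$ be the integrals of $F_je^{i\omega_jt}$ over the first vertical segment and over $\mathcal C$. Then
\begin{equation}\label{split}
J(Z)=\B_j(Z)+\tilde J_j(Z)-e^{i\omega_j\T(Z)}\B_j(\PP Z).
\end{equation}
By \eqref{darboux}, the phase in $\tilde J_j$ is $j\Phi$, where $\Phi=i\nu t-\log\chi_0(y^*)$. For $e=\mu=0$,
\[\Phi=(N|\nu|-1)\log y+\text{const},\qquad y=1+s^2 .\]
Since $N|\nu|>1$, the maximum of $\Re\Phi$ on $\mathcal C$ is attained only at $s=0$, which is a nondegenerate saddle. For small $e$ and $\mu$ there is thus a nearby saddle $s_c$, through which we pass $\mathcal C$. Put $G(Z)=\Re\Phi(s_c)$.

By \eqref{reg}, at $s=0$ we have $dt/ds=0$ and, because $\mu\ne0$, $dy^*/ds\ne0$. Hence $s_c\ne0$, and $dt/ds\ne0$ at $s_c$. Laplace's method gives, uniformly in $Z$,
\begin{equation}\label{laplace}
\tilde J_j(Z)=e^{j\Phi(s_c)}\big(C(Z)+O(1/j)\big),\qquad C(Z)\ne0 .
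\end{equation}
Here the terms $b_lg_l$ are integrated separately, on a contour which passes close to $s=0$. They are exponentially smaller, because $|\chi_0|\approx I/a_*^2<I/\sqrt{a_*}$ at $s=0$.

\emph{Step 4: one collision dominates.} We claim that
\begin{equation}\label{dom}
\sup_{k\ne0}G(Z_k)<G(Z_0).
\end{equation}
For fixed $e$, the function $G$ is analytic in $(\sigma_c,p,\mu)$, up to $\mu=0$. At $\mu=0$ we have $s_c=0$, so
\[G=\Re(i\nu t_c)+\log|y^*(t_c)|-\log I,\]
where $t_c$ is the collision time of the Kepler orbit. This function is even in $\sigma_c$, by reversibility.

Take $p=0$ and measure time from the conjunction. With $\mathsf E=e^{i\ell}$, where $\ell=\sigma_c+(1-1/N)t$ is the mean anomaly,
\[
y=a_*e^{-it/N}\Big(1+e\Big(\frac{\mathsf E}2-\frac3{2\mathsf E}\Big)+O(e^2)\Big),\qquad yy^*=a_*^2\Big(1-e\Big(\mathsf E+\frac1{\mathsf E}\Big)+O(e^2)\Big).
\]
At $y=1$ we have $\mathsf E=\rho e^{i\sigma_c}+O(e)$, where $\rho=a_*^{N-1}$. Therefore
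\begin{equation}\label{G}
G=-N|\nu|\log a_*-\log\frac I{a_*^2}-e\Big(N|\nu|\Big(\frac\rho2-\frac3{2\rho}\Big)+\rho+\frac1\rho\Big)\cos\sigma_c+O(e^2).
\end{equation}
As $N\to\infty$, $\rho^2$ tends to $\exp(4/3)>3$. So the bracket is positive for large $N$. For small $e$, the function $G(\cdot,0,0)$ then has a strict and nondegenerate global maximum at $\sigma_c=\pi$.

Now let $\mu>0$, and put $d_k=|\sigma_c(Z_k)-\pi|$, so that $d_0=0$. Let $p_k$ be the value of $p$ at $Z_k$. For $k\ne0$ we have $d_k\ge c\min(1,\sqrt\mu\,|k|)$. Since $W'(\pi)=0$, we also have $|p_{k+1}-p_k|\le C\mu(d_k+\sqrt\mu)$. Summing, and using $p_k=O(\sqrt\mu)$ when $d_k$ is not small, we get $|p_k-p_0|\le C\sqrt\mu\,d_k^2$. Moreover $\partial_{\sigma_c}G(Z_0)=O(\mu)$, by evenness. Hence
\[G(Z_k)-G(Z_0)\le-cd_k^2+C\mu d_k+C\sqrt\mu\,d_k^2\le-\tfrac c2d_k^2 .\]
This proves \eqref{dom}. It also shows that $G(Z_*)<G(Z_0)$.

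\emph{Step 5: conclusion.} Put $G_*=G(Z_*)$ and $G_0=G(Z_0)$. If $e^{i\omega_jT}=1$, then $\M=\tilde J_j(Z_*)$ by \eqref{split}, and \eqref{laplace} applies. Otherwise take $\B=\B_j+\tilde J_j(Z_*)/(1-e^{i\omega_jT})$, for which
\[J^\B(Z)=\tilde J_j(Z)-\tilde J_j(Z_*)\frac{1-e^{i\omega_j\T(Z)}}{1-e^{i\omega_jT}} .\]
This function vanishes at $Z_*$ and has Lipschitz constant at most $e^{Cj}$. Since $Z_k\to Z_*$ exponentially, the terms with $|k|\ge C'j$ contribute $O(e^{j(G_0-1)})$ to $\M$, if $C'$ is large. By \eqref{dom}, the other terms add up to $\tilde J_j(Z_0)+O(je^{j(G_0-c)})$. So $|\M|\asymp e^{jG_0}$.

The limit \eqref{rate} follows from \eqref{G}. Its derivative has the sign of
\[-\big(I^{3/2}-1-\log I^{3/2}+3\log a_*\big),\]
which is negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mel}]
If only the $\zeta$-component of $\xi$ is nonzero, then $\F_1$ is a nonzero multiple of $g$, and Lemma~\ref{l:zeta} applies.

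Otherwise, let $l\ge3$ be the innermost planet on which $\xi$ has a nonzero component. For some $\iota$, the function $\F$ contains the terms $F_je^{i\omega_jt}$ of this planet, with coefficients of constant nonzero modulus. The sequence $e^{i\omega_jT}$ is geometric. So it is either identically $1$, or bounded away from $1$ along a subsequence. Let $\omega=\omega_j\to-\infty$ along such a sequence.

By \eqref{nonres}, each planet $l'\ge l$ contributes at most one term to $\F_\omega$. This term has a bounded coefficient and index $|\omega/\nu(\alpha_{l'})|+O(1)$. By Proposition~\ref{p:high}, its contribution to $\M(\F_\omega,\omega)$ is
\[O\big(\exp(|\omega|\,G_\bullet(\alpha_{l'})/|\nu(\alpha_{l'})|)\big),\]
where $G_\bullet$ is $G_*$ for all the planets or $G_0$ for all the planets. For $l'=l$ this is the exact order. On $\A$ the radii are uniformly separated. So, by \eqref{rate}, the exponent is strictly largest for $l'=l$ when $e$ and $\mu$ are small. Hence $\M(\F_\omega,\omega)\ne0$ for large $j$.
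\end{proof}

\section{Shadowing with feedback}\label{s:shadow}

From now on $e$ and $\mu$ are fixed so that Proposition~\ref{p:horse} and Theorem~\ref{t:mel} hold. Let $W^u_r$ and $W^s_r$ denote the local strong unstable and strong stable curves of the points of $\Lambda$, with $r>0$ small and fixed.

\subsection{Pushing in a given direction}

\begin{lemma}\label{l:growth}
If $\M(F,\omega)\ne0$, there are $c>0$ and arbitrarily long orbit segments $Y:[0,t]\to\Lambda$ such that $\big|\int_0^tF(Y(s))e^{i\omega s}ds\big|\ge ct$.
\end{lemma}

\begin{proof}
If $e^{i\omega T}=1$, take $\gamma$. Otherwise, up to a bounded error, the integral is the sum of the values of $J^\B$ at the successive returns to $\Sigma$, weighted by their phases.

Consider an orbit whose passages near $Z_0$, at times $s_0=0,s_1,\dots$, are separated by $k_0,k_1,\ldots\in[k,k+k']$ returns. Let $k\to\infty$. Then $s_{l+1}-s_l=k_lT+\tau+o(1)$, and the $l$-th excursion contributes $e^{i\omega s_l}\M+o(1)$. Moreover, $s_l$ depends on $k_l,k_{l+1},\dots$ only by $o(1)$.

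If $e^{i\omega T}\ne-1$, we can fix $k'$ and choose the $k_l$ one after another so that $\Re(e^{i\omega s_l}\M)\ge|\M|/4$ for $l\ge1$. If $e^{i\omega T}=-1$, we choose the parities of the $k_l$ so that these real parts are at least $-o(1)$. Two consecutive ones cannot both be small, because $\tau/T$ is irrational and so $e^{i\omega\tau}$ is not real. In both cases the sum grows linearly.
\end{proof}

For $Y_1\in\Lambda$, let
\[\Delta(\alpha,\theta,Y_1,t)=\int_0^te^{-s\Omega}f(\theta+\nu s,\psi^sY_1)\,ds .\]
Without the error terms, \eqref{red} sends $u$ to $e^{t\Omega}(u+\Delta)$ in time $t$.

\begin{proposition}\label{p:push}
For all $b,t_->0$ there is $t_+$ with the following property. For all $\alpha\in\A$, $\theta\in\TT^{n-2}$, $Y_0\in\Lambda$ and every unit vector $\xi\in\VV$, there are $Y_1\in\Lambda\cap W^u_{r/2}(Y_0)$ and $t\in[t_-,t_+]$ such that
\[\langle\xi,\Delta(\alpha,\theta,Y_1,t)\rangle<-b .\]
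\end{proposition}

\begin{proof}
By the local product structure of $\Lambda$, a choice of $(Y_1,t)$ with $Y_1\in W^u_{r/4}(Y_0)$ can be continued to nearby data. By compactness, it is thus enough to find such a choice for fixed data, with no upper bound on $t$. Note that $\langle\xi,\Delta\rangle=\int_0^t\F(s,\psi^sY_1)\,ds$.

Take $\omega$ from Theorem~\ref{t:mel}, and a segment $Y$ of length $t'$ from Lemma~\ref{l:growth} applied to $\F_\omega$. The real function
\[\Theta(s)=\frac1{t'}\int_0^{t'}\F(s+s'',Y(s''))\,ds''\]
is quasiperiodic. It has zero mean, and its coefficient of frequency $\omega$ has modulus at least $c$. So the mean of $|\Theta|$ is at least $c$, and $\inf\Theta\le-c/2$.

The function $\Theta$ inherits the almost periods and the Lipschitz constant in time of $\F$. Hence there are $\ell,\eta>0$, independent of the segment, such that every interval of length $\ell$ contains an interval of length $2\eta$ on which $\Theta\le-c/4$.

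Mixing and the local product structure give $s_*$, depending only on $\eta$ and $r$, with the following property. For all $Y_0,Y_2\in\Lambda$ and $s\ge s_*$, there are $Y_1\in\Lambda\cap W^u_{r/4}(Y_0)$ and $s'$ with $|s'-s|\le\eta$ such that $\psi^{s'}Y_1\in W^s_r(Y_2)$. Apply this with $Y_2=Y(0)$, choosing $s\le s_*+\ell$ so that $\Theta(s')\le-c/4$. Since the two orbits converge exponentially,
\[\int_0^{s'+t'}\F(s,\psi^sY_1)\,ds\le C+t'\Theta(s')\le C-ct'/4,\]
where $C$ does not depend on $t'$. It remains to take $t'$ large.
\end{proof}

\subsection{Orbits of the full system}

\begin{proposition}\label{p:shadow}
There are $R,\eps>0$ with the following property. Assume \eqref{masses}, and let $\alpha:[0,\infty)\to\A$ have Lipschitz constant at most $\eps m$. Then there is a solution such that, for all $t\ge0$, the point $Y(t)$ lies in $M$ and the vector $u(t)$, computed with the base point $\alpha(t)$, satisfies $|u(t)|\le R$.
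\end{proposition}

\begin{proof}
Call a $C^1$ curve $s\in[-r,r]\mapsto(Y,\theta,u)(s)$ \emph{$\eta$-admissible over $Y_0\in\Lambda$} if the following three conditions hold:
\begin{itemize}
\item $Y(\cdot)$ is $\eta$-close in $C^1$ to the arc length parametrization of $W^u_r(Y_0)$;
\item $|\theta'|\le\eta$;
\item $|u'|\le C_1$, for a constant $C_1$ chosen below.
\end{itemize}

\emph{One step of the limit system.} Drop the errors in \eqref{red}. Let $Y_1\in\Lambda\cap W^u_{r/2}(Y_0)$ and $t\in[t_-,t_+]$. For small $\eta$, the curve $Y(\cdot)$ meets the weak stable manifold of $Y_1$ at a point $O(\eta)$-close to $Y_1$. Follow a short arc through this point for a time $t+O(\eta)$, adjusted so that the point lands on the strong stable curve of $\psi^tY_1$.

By the inclination lemma, the $Y$-projection of the image is $(\eta/2)$-close in $C^1$ to $W^u_r(\psi^tY_1)$, if $t_-$ is large. Arc length is expanded by at least $ce^{\lambda t}$, for some $\lambda>0$, while $\theta$ is translated and $u$ is rotated and forced. So the new slopes satisfy
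\[
|\theta'|\le Ce^{-\lambda t}\eta,\qquad |u'|\le Ce^{-\lambda t}(C_1+\eta t)+C\sup|\partial_Yf|\int_0^te^{-\lambda(t-s)}ds .
\]
We fix $C_1$, and then $t_-\ge2$, so that these are at most $\eta/2$ and $C_1/2$. Both constants are independent of $\eta$, $t_+$ and $R$.

\emph{Choice of the constants.} Put $b=C_1r+3$, and take $t_+$ from Proposition~\ref{p:push}. Let $C_2$ bound $|\Delta|$ for times up to $t_++1$. Set
\[R_0=C_2^2,\qquad R=R_0+4(C_2+b).\]
Next take $\eta$ small, and finally $\eps$. On $|u|\le R$ and for times up to $t_++1$, the flow of \eqref{red} is $O(\eps)$-close in $C^1$ to the limit flow. So the true image of an $\eta$-admissible curve contains an $\eta$-admissible curve.

\emph{The feedback.} Start with the curve $W^u_r(Y_0)\times\{\theta\}\times\{0\}$. Suppose that at some time we have an admissible curve with midpoint $(Y,\theta,u)$. Freeze the base point at the current value of $\alpha$. Apply Proposition~\ref{p:push} with $\xi=u/|u|$ (any unit vector if $u=0$), and perform the corresponding step. Then move the base point to the new value of $\alpha$. This translates $u$ by at most $\eps(t_++1)\le1$.

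Since $e^{t\Omega}$ is an isometry, the midpoint of the new curve satisfies, for small $\eta$ and $\eps$,
\[|u_{\rm new}|\le|u+\Delta|+C_1r+2 .\]
If $|u|\ge R_0$, then
\[|u+\Delta|\le|u|+\langle\xi,\Delta\rangle+\frac{|\Delta|^2}{2|u|}\le|u|-b+\tfrac12,\]
and so $|u_{\rm new}|\le|u|$. If $|u|<R_0$, then $|u_{\rm new}|\le R_0+C_2+b$. By induction, all the arcs stay in $|u|\le R$ during all the steps, and their $Y$-components stay close to $\Lambda$.

The preimages of the successive curves are nested compact arcs of the first curve. Any point of their intersection gives the required solution.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

Choose $N_0$ so large that, for $N\ge N_0$, Lemma~\ref{l:hill} and \eqref{lap} hold, $a_*^2<2$, and $a_*^{2(N-1)}>3$. None of these conditions involves $n$, $\A$ or $\delta$. Choose $e<\delta/2$, and then $\mu$, as in Proposition~\ref{p:horse} and Theorem~\ref{t:mel}. Then choose $R$ and $\eps$ as in Proposition~\ref{p:shadow}.

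Apply that proposition with initial time $-k$, and let $k\to\infty$. The solutions stay in a compact set without collisions. A subsequence therefore converges to a solution which satisfies the same bounds for all $t\in\RR$. Along it,
\begin{gather*}
a_1=1+O(m),\qquad e_1=O(m),\qquad a_2=a_*+O(\sqrt\mu)+O(\eps),\qquad e_2=e+O(\sqrt\mu)+O(\eps),\\
a_j=\alpha_j(t)+O(\mu)+O(m),\qquad e_j=O(\mu)+O(m)\qquad(j\ge3).
\end{gather*}
The constants in the terms $O(\mu)$ and $O(\sqrt\mu)$ do not depend on $\mu$. Taking $\mu$ and then $\eps$ small proves Theorem~\ref{main}.

For Corollary~\ref{cor}, let $\A$ be the convex hull of the itinerary. Apply the theorem, with $\delta/2$ in place of $\delta$, to a slow piecewise linear path through $\alpha^1,\dots,\alpha^k$. On a compact time interval, solutions of the spatial problem depend continuously on the masses and on the initial conditions. This gives the open set. The bounds on the mutual distances follow from those on the $a_j$ and $e_j$. \qed

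\appendix

\section{The symmetric homoclinic orbit of the standard map}\label{a:std}

Write the standard map as $\nabla^2x_k=K\sin x_k$, where $\nabla^2x_k=x_{k+1}-2x_k+x_{k-1}$. Parametrize the unstable branch of $0$ by $x_k=x(s+k)$, where $x(s)$ is positive and increasing for very negative $s$. While it stays in $(0,\pi)$, the sequence $x_k$ is increasing and convex. So there is a first $s$ with $x(s)=\pi$, and we take it to be $s=0$.

Put $x_k=x(k)$, $p_k=x_{k+1}-x_k$ and $\xi_k=x'(k)$. Then $p_k>0$ for $k\le0$, and $\nabla^2\xi_k=K\xi_k\cos x_k$. For $k\le-1$, the concavity of the sine on $[0,\pi]$ gives
\[\nabla^2p_k=K(\sin x_{k+1}-\sin x_k)\le Kp_k\cos x_k .\]
The Wronskian $\mathsf w_k=\xi_{k+1}p_k-\xi_kp_{k+1}$ tends to $0$ as $k\to-\infty$. For $k\le-1$ it satisfies
\[\mathsf w_k-\mathsf w_{k-1}=p_k\nabla^2\xi_k-\xi_k\nabla^2p_k\ge0\]
as long as $\xi_k>0$. By induction, $\mathsf w_k\ge0$ and $\xi_{k+1}>0$ for all $k\le-1$. In particular $\xi_0>0$, so the branch crosses $x=\pi$ transversally.

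The orbit is symmetric: $x_{-k}=2\pi-x_k$. The solution of the variational equation which decays at $+\infty$ is therefore $\xi_{-k}$. So the homoclinic orbit is a tangency if and only if $\xi_1=\xi_{-1}$. For $K=2$ we have $\xi_1=(2-K)\xi_0-\xi_{-1}=-\xi_{-1}\ne\xi_{-1}$, and the orbit is transverse.

Finally, summing $p_k^2-p_{k-1}^2=K\sin x_k\,(x_{k+1}-x_{k-1})$ gives $p_k^2\le2\pi K$. Thus the orbit lies well inside $|P|\le10$.

\section{The coefficients of the disturbing function}\label{a:lap}

We prove \eqref{lap}. Let $\varrho=1/a_*$ and $\partial=\varrho\,d/d\varrho$. Let $b_s^{(j)}$ be the Laplace coefficients at $\varrho$. By \cite[App.~B]{MD},
\begin{gather*}
A=\tfrac\varrho2(2N-1+\partial)\,b_{1/2}^{(N-1)},\qquad A_1=-\tfrac\varrho2(2N+\partial)\,b_{1/2}^{(N)},\\
S=\tfrac{\varrho^2}8\,b_{3/2}^{(1)},\qquad S_1=-\tfrac{\varrho^2}4\,b_{3/2}^{(2)} .
\end{gather*}
The coefficients $B/\varrho$ and $B_1/\varrho$ are polynomials of degree two in $(N,\partial)$, applied to $b_{1/2}^{(2N-2)}$ and $b_{1/2}^{(2N-1)}$ respectively.

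We use the representation
\[
b_{1/2}^{(j)}(e^{-x})=\frac2\pi e^{x/2}\int_x^\infty\frac{e^{-jt}\,dt}{\sqrt{2\cosh t-2\cosh x}} .
\]
Rescaling $t$ by $N$ shows that this is a smooth function of $(Nx,\,j/N,\,1/N)$, up to $1/N=0$, when $Nx$ and $j/N$ are positive. The quantity $Nx=N\log a_*$ is itself a smooth function of $1/N$, with limit $2/3$.

It follows that $A/N$, $A_1/N$, $B/N^2$ and $B_1/N^2$ are smooth functions of $1/N$ near $0$. The limits of $A/N$ and $-A_1/N$ are equal and positive. Hence $A>0$ for large $N$, and, for some constants $k_i$,
\[1+A_1/A=k_1/N+O(N^{-2}),\qquad \tilde B=k_2N^2+k_3N+O(1).\]
On the other hand, $S=k_4N^2+O(N)$, and
\[
S_1+2S=\frac{\varrho^2}{4\pi}\int_{-\pi}^\pi\frac{\cos\phi-\cos2\phi}{(1-2\varrho\cos\phi+\varrho^2)^{3/2}}\,d\phi=\frac3{4\pi}\log N+O(1).
\]
Since $\tilde S=(S_1+2S)-2S(1+A_1/A)$, we obtain
\[3\tilde S-\tilde B=k_5N^2+k_6N+\frac9{4\pi}\log N+O(1).\]
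Whatever the values of $k_5$ and $k_6$, this is nonzero for large $N$.

\end{document}
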